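# The freezing transition of random satisfiability problems at large $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A solution of a constraint satisfaction problem is unfrozen if the whitening procedure releases all its variables. The freezing transition is the density of constraints at which the last unfrozen solution disappears. A replica symmetric computation of Braunstein, Dall'Asta, Semerjian and Zdeborová placed it, for large arity $k$, near half the satisfiability threshold, while the rigorous bounds were a factor of order $k/\ln k$ apart. We prove that the transition is sharp in random $k$-SAT and NAE-$k$-SAT, and we locate it with relative error $O(k^{-9/4}\ln k)$. This establishes the factor $1/2$ and its predicted corrections of order $1/k$. It also shows that the replica symmetric value is too large at order $1/k^2$, by an amount that we determine. The upper bound holds for regular formulas as well.

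## I. Introduction

A random $k$-SAT formula consists of $\alpha N$ clauses on $N$ Boolean variables, each requiring that one of $k$ random literals be true. In the Not All Equal (NAE) version each clause also requires a false literal. Solutions cease to exist at a density $\alpha_{\rm sat}$, asymptotic at large $k$ to $2^k\ln 2$ and $2^{k-1}\ln 2$ respectively. This transition is now well understood. The $k$-SAT threshold was identified for large $k$ in [2]. Recent works prove that the threshold exists for every $k\ge3$ in both problems [3–5], and determine it for $k$-SAT [6,7].

Less is known about the transitions inside the satisfiable phase. The whitening procedure [8,9] starts from a solution and repeatedly replaces by a joker any variable that no clause holds in place. The variables that remain are called frozen. Typical solutions acquire frozen variables at the *rigidity* transition, and all solutions have them beyond the *freezing* transition $\alpha_{\rm f}$. Efficient algorithms are observed to return unfrozen solutions, so freezing has been proposed as a limit to their range [10,1].

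The rigidity transition of NAE-$k$-SAT was located rigorously by Molloy and Restrepo [11], who call it the freezing threshold. It occurs at a density of order $\alpha_{\rm sat}\ln k/k$. In the other direction, Achlioptas and Ricci-Tersenghi [9] proved for $k$-SAT that every cluster has a fraction $1-a$ of frozen variables above a density asymptotic to $\alpha_{\rm sat}/(1+a(1-a))$. At best this gives $\frac45\alpha_{\rm sat}$. To our knowledge neither scale has been improved. Braunstein, Dall'Asta, Semerjian and Zdeborová [1] studied the large deviations of the whitening by the non-rigorous replica symmetric (RS) cavity method. They obtained an explicit estimate asymptotic to $\alpha_{\rm sat}/2$, a scale they report was conjectured by Achlioptas. They expected their estimate to be an upper bound, correct at leading order.

In this paper we prove that $\alpha_{\rm f}\sim\alpha_{\rm sat}/2$, with enough precision to find the first error in the RS estimate. The error has a simple origin. The first $O(N/k^2)$ variables to be whitened are constrained essentially by a 2-SAT formula. A count of solutions includes all the assignments of this formula, although only the existence of one matters.

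The proofs draw on several earlier ideas. We explore the whitening by Scalia-Tomba's construction, used for bootstrap percolation in [12] and for its large deviations in [13]. We count partial configurations [8] instead of solutions, as in [15,2], and use a generating function identity for 2-SAT from [14]. Following Frieze [16], we combine a weak second moment bound with concentration. Our concentration argument builds on the capped hitting times, shortened clauses and variable deletion estimates of [3,4,6], which serve in [7] to amplify probabilities $e^{-o(N)}$ for satisfiability. We need a version for unfrozen solutions that amplifies probabilities $e^{-cN}$, with $c$ explicit in $k$. The splitting of clauses by sign used in those works is unavailable for NAE-$k$-SAT, and we replace it by the Park–Pham theorem [17].

Section II gives the definitions and results. The upper bound is proved in Sec. III and the lower bound in Sec. IV, and Sec. V lists what remains open. The longer computations are in Appendices A to E.

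## II. Definitions and main results

### A. The $k$-SAT and NAE-$k$-SAT ensembles

A clause is a set of $k$ literals on distinct variables. Put $\mathcal C=\{0\}$ for $k$-SAT, $\mathcal C=\{0,1\}$ for NAE-$k$-SAT, and $\kappa=|\mathcal C|$. A clause is *violated* if all its literals take a common value $c\in\mathcal C$. We use the reduced density
$$r=\kappa\alpha/2^k ,$$
for which the satisfiability threshold tends to $\ln2$.

In the *standard ensemble* each possible clause is present an independent Poisson number of times, with mean $rN/(\kappa\binom Nk)$. Our properties are monotone, so the results also hold with exactly $\lfloor\alpha N\rfloor$ independent clauses. In the *regular ensemble* each variable occurs $l+1=k\alpha$ times. The occurrences are arranged uniformly at random, conditioned on no repetition within a clause, and their signs are independent and fair.

Throughout, $k$ exceeds a large absolute constant, and our estimates are made for $r\in[1/3,2/5]$. The constants in $O(\cdot)$ are absolute. The notations $o(\cdot)$ and "with high probability" (w.h.p.) refer to $N\to\infty$ at fixed $k$. We omit inessential integer parts.

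### B. The whitening dynamics

In a partial configuration $\xi\in\{0,1,*\}^N$, variables equal to $*$ are *white* and the others are *assigned*. A clause *blocks* $v$ if it has no white variable, is satisfied, and would be violated by flipping $v$. It blocks at most one variable. An assigned variable is *free* if no clause blocks it.

The whitening turns free variables white, one at a time, until none is left. A free variable stays free, so the outcome does not depend on the order. When the process starts from a solution, the variables still assigned at the end are *frozen*. The solution is *unfrozen* if there are none.

Let $\sigma$ be an assignment and $\pi$ an order of the variables. A clause *accepts* the pair $(\sigma,\pi)$ if its literals, the $\pi$-first one excepted, do not take a common value in $\mathcal C$. A clause fails to accept exactly when it is violated or blocks its first variable. Hence $\sigma$ is an unfrozen solution if and only if some $(\sigma,\pi)$ is accepted by all clauses. In effect each clause loses one literal, which explains the factor $1/2$.

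A clause is *open* in $\xi$ if its assigned literals take a common value $c\in\mathcal C$. Its *length* is its number of white variables. We call $\xi$ *valid* if no open clause has length 0 or 1. Solutions are valid, and whitening a free variable preserves validity.

### C. The replica symmetric prediction

Let $w>0$ solve $e^w=1+(k-1)w$, so that $w=\ln k+\ln\ln k+O(1)$. Let $u$ be the largest root in $(0,1)$ of $rk(k-1)u^{k-2}(1-u)=1$. Up to terms exponentially small in $k$, the entropy of unfrozen solutions predicted in [1, App. C] is
$$s(r)=\ln2-r(1+u^{k-1})-\ln(1-u)-\frac{(k-1)^2}{k}u+\Big(\frac{w}{rk}\Big)^{\frac1{k-1}}\Big(k-2-\frac{k-1}{k}w\Big). \tag{1}$$
We use (1) only as the definition of a function. Appendix E shows that $s'=-2+O(\ln k/k)$, and that $s$ vanishes at
$$r_\infty=\frac{\ln2}{2}+\frac1{2k}\Big[\frac{\Lambda^2}{2}+(w+1)\Lambda+w-\frac1w\Big]+O\Big(\frac{\ln^3k}{k^2}\Big),\qquad \Lambda=\ln\frac{k\ln2}{2w}. \tag{2}$$
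This is the RS threshold. Its leading correction is $\frac34(\ln k)^2/k$.

### D. Main results

For a sufficiently large absolute constant $C$, put
$$r_\pm=r_\infty-\frac{1}{4k^2\ln2}\pm C\,\frac{\ln k}{k^{9/4}} . \tag{3}$$

**Theorem.** *The following holds for $k$-SAT and NAE-$k$-SAT, for all large enough $k$.*

*(i) In the standard ensemble there is a sequence $r_{\rm f}(k,N)$ such that, for every $\epsilon>0$, w.h.p. an unfrozen solution exists at density $r_{\rm f}-\epsilon$ and none exists at $r_{\rm f}+\epsilon$. For all large $N$,*
$$r_-\le r_{\rm f}(k,N)\le r_+ .$$

*(ii) In both the standard and the regular ensembles, if $r\ge r_+$ then w.h.p. every solution has at least $(1-\frac{\ln k}{k})N$ frozen variables.*

In particular $r_{\rm f}$ has the expansion (2), yet lies strictly below $r_\infty$. For regular NAE-$k$-SAT, part (ii) shows that the degree threshold $l_\infty$ of [1] is too large by an amount asymptotically at least $2^{k-1}/(4k\ln2)$.

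The proofs show that the transition is governed by
$$\Sigma(r)=s(r)-\frac1{4g_0},\qquad g_0=rk(k-1). \tag{4}$$
Since $\Sigma'=-2+O(\ln k/k)$, its zero is $r_\infty-1/(4k^2\ln2)+O(k^{-3}\ln^2k)$.

## III. A large deviation treatment

### A. Release times

Fix $\xi$ with $j=xN$ white variables. Let $U_j$ be its white set, and $U_{i+1}=U_i\cup\{v_{i+1}\}$ the successive white sets. An assigned variable $v$ is free at stage $i$ if every clause blocking it in $\xi$ meets $U_i$. For a fixed set $U_i\not\ni v$ this has probability
$$p_N(i)=\exp\Big[-rN\tbinom{N-i-1}{k-1}\big/\tbinom Nk\Big]=p(i/N)+o(1),\qquad p(y)=e^{-rk(1-y)^{k-1}} .$$

Reveal at each stage only which variables are free. Distinct variables are blocked by disjoint families of clauses. So each blocked variable becomes free at the next stage independently, with probability $(p_N(i+1)-p_N(i))/(1-p_N(i))$. The process can therefore be generated from i.i.d. *release times* $Y_v\ge j$, with $\mathbb P(Y_v\le i)=p_N(i)$ for $i\ge j$.

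We whiten the variables by increasing release time, breaking ties by index. The variable of *rank* $d$ is $v_{j+d}$, and its release time is the order statistic $Y_{(d)}$. The process continues as long as $Y_{(d)}<j+d$.

Put
$$g(y)=\frac{p'(y)}{p(y)}=g_0(1-y)^{k-2},\qquad \ell(y)=\ln p'(\min(y,x_2)),$$
where $rk(1-x_2)^{k-1}=w$. Then $2/k<x_2<\ln k/k$. The ratio $p''/p'=g-(k-2)/(1-y)$ changes sign once, beyond $x_2$. So $p$ is convex and then concave, and $\ell$ is nondecreasing. The equation for $w$ says that the tangent to $p$ at $x_2$ passes through $(1,1)$. Thus $p$ lies above this tangent on $[x_2,1]$, and $\Gamma(y)=\int_0^ye^{-\ell}\,dp$ satisfies
$$\Gamma(y)=y\ \text{ on }[0,x_2],\qquad \Gamma(y)\ge y\ \text{ on }[x_2,1],\qquad\Gamma(1)=1. \tag{5}$$

Call the whitening *long* if it reaches $x_2N$ white variables. As $\ell$ is constant beyond $x_2$, a long whitening satisfies
$$\ell(Y_{(d)}/N)\le\ell((j+d)/N)\quad\text{for all }d. \tag{6}$$

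### B. The residual 2-SAT formula

An open clause of length 2 requires one of its two white literals to differ from $c$. These requirements form a 2-SAT formula on the white variables, the *residual formula*. Each of its $4\binom j2$ possible clauses has an independent Poisson multiplicity, with mean
$$\lambda=rN\tbinom{N-j}{k-2}\big/\tbinom Nk=(g(x)+o(1))/N .$$

Call a 2-SAT formula *acyclic* if, for some assignment and order, every clause is satisfied by its later variable. If $\xi$ is obtained by partially whitening a solution, its residual formula is acyclic. Indeed, the configuration was valid just after the earlier variable of a residual clause was whitened, so the later variable satisfies that clause.

Let $A_j$ be the probability of acyclicity. We prove in Appendix A that
$$\frac1N\ln A_j\le x\ln(2xg(x))-x^2g(x)+\frac1{4g(x)}+o(1), \tag{7}$$
and that $A_j$ stays bounded away from zero if $2xg(x)<1$.

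Validity has probability $\exp(-Nr[(1-x)^k+2kx(1-x)^{k-1}]+o(N))$. Validity, the residual formula, the longer open clauses and the whitening from $\xi$ involve disjoint families of clauses. They are therefore independent.

### C. The disappearance of unfrozen solutions

We show that
$$\mathbb P(\text{some solution has a long whitening})\le\exp\big(N[\Sigma(r)+O(k^{-9/4}\ln k)]\big). \tag{8}$$
Put $\Psi=\ln2-r+\int_0^1\ell$. By Appendix E,
$$\Sigma=\Psi+\frac1{4g_0}+O(k^{-3}). \tag{9}$$
Let $X=k^{1/4}/g_0$ and $\beta=4k^{-1/4}/g_0$. We distinguish two kinds of solutions with a long whitening.

Those of the first kind have at least $\beta N$ free variables at every stage $i\le XN$. Then $Y_{(d)}\le d-\beta N$ for $\beta N\le d\le XN$. We have $\ell'\ge g_0/2$ on $[0,X]$ and $(X-\beta)\beta g_0/2\ge1/g_0$. Together with (6) this gives
$$\sum_v\ell(Y_v/N)\le N\Big[\int_0^1\ell-\frac1{g_0}\Big]+o(N).$$
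By (5), and counting the atom at zero, $\mathbb Ee^{-\ell(Y/N)}\to1+1/g_0$. The exponential Markov inequality bounds the probability of the last display by $\exp(N\int_0^1\ell+o(N))$. An assignment is a solution with probability $e^{-rN}$. So the expected number of solutions of the first kind is at most $e^{N\Psi+o(N)}$.

A solution of the second kind passes through a configuration $\xi$ with $j=xN\le XN$ white variables and $q<\beta N$ free ones. This $\xi$ is valid, its residual formula is acyclic, and its whitening is long. By (6), the sum of $\ell(Y_v/N)$ over its blocked variables is at most $N\int_x^1\ell-q\ell(x)+o(N)$. By (5), $\mathbb E[e^{-\ell(Y/N)};Y>j]=1-x+o(1)$.

Choose the $q$ free variables and apply Markov's inequality to the others. Since $pe^{-\ell}=1/g$ at $x$, a fixed $\xi$ has a long whitening with fewer than $\beta N$ free variables with probability at most
$$(1-x)^{N-j}\,e^{N\int_x^1\ell+o(N)}\sum_{q<\beta N}\frac{(N/g(x))^q}{q!}.$$
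The sum is at most $N(e/\beta g(x))^{\beta N}=\exp(O(Nk^{-9/4}\ln k))$. Multiplying the other factors by the number $\binom Nj2^{N-j}$ of configurations and by the probability of validity gives $e^{NF(x)+o(N)}$, where
$$F(x)=-x\ln x+(1-x)\ln2-r(1-x)^k-2rkx(1-x)^{k-1}+\int_x^1\ell .$$
One finds $F(0)=\Psi$ and $F'=2xg-1-\ln(2xg)$. Put $z=g_0x\le k^{1/4}$. Since $g(x)=g_0(1+O(z/k))$, this and (7) yield
$$F(x)=\Psi+\frac{z^2-z\ln2z}{g_0}+O\Big(\frac{(1+z)^3}{k^3}\Big),\qquad \frac{\ln A_j}N\le\frac{z\ln2z-z^2+\frac14}{g_0}+O\Big(\frac{(1+z)^3}{k^3}\Big). \tag{10}$$
The sum of the two is at most $\Psi+1/(4g_0)+O(k^{-9/4})$, whatever the value of $z$. Summing over $j$ proves (8).

As $x_2<\ln k/k$, part (ii) of the Theorem follows in the standard ensemble, by monotonicity in $r$. Appendix D transfers it to the regular ensemble.

## IV. The existence of unfrozen solutions

### A. A weighted count of partial configurations

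Let $x_0=1/(2g_0)$ and $j=x_0N$. The residual formula is then just subcritical, since $2x_0g(x_0)<1$. Call a configuration $\xi$ with $j$ white variables *good* if all its open clauses have length exactly 2, its residual formula is acyclic, and its whitening turns every variable white.

A good $\xi$ yields an unfrozen solution. Give its white variables the values and order provided by acyclicity, and put the other variables after them in whitening order. Every clause accepts the resulting pair.

Call a nonempty set $D$ of assigned variables *closed* if every clause blocking a variable of $D$ contains another variable of $D$. Call it *small* if $|D|\le N/2k$. Let $m(\xi)$ be the minimal size of a set of assigned variables that meets every small closed set. Define
$$W(\xi)=k^{-3m(\xi)}\,\mathbb I(\xi\text{ good}),\qquad Z=\sum_\xi W(\xi).$$
Appendix B shows that the weight costs little:
$$\mathbb EZ\ge\exp\big(N[\Sigma(r)-O(k^{-7/3}\ln k)]\big). \tag{11}$$

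### B. The second moment

Let $\delta(\xi,\xi')$ be the fraction of variables assigned opposite values in $\xi$ and $\xi'$. For NAE-$k$-SAT, $W$ is invariant under a global flip, and we first flip $\xi'$ if this lowers $\delta$. We split the pairs into three ranges.

*Close pairs, $\delta\le1/(5k)$.* Let $\xi'$ and $\xi''$ be good and close to $\xi$. They differ in at most $2N/(5k)+3j\le N/2k$ coordinates. Let $D$ be the set of variables assigned in $\xi'$ on which $\xi''$ differs. If $\xi'\ne\xi''$ then $D\ne\emptyset$, since both have $j$ white variables. Moreover $D$ is closed for $\xi'$. Indeed, a clause blocking $v\in D$ with no other variable in $D$ would be open in $\xi''$, with length at most 1.

So $\xi'$ is determined, among the good configurations close to $\xi$, by a set $B$ of size $m(\xi')$ and its values on $B$. For every formula, the total weight close to $\xi$ is then at most
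$$\kappa\sum_B(2k^{-3})^{|B|}\le2e^{2N/k^3}.$$

*Intermediate pairs, $1/(5k)<\delta\le1/20$.* The weight $W(\xi)$ depends only on the family $\mathcal R(\xi)$ of possible clauses that are open or blocking in $\xi$. Consider the clauses that avoid both white sets, are violated by $\xi'$, and contain between $2$ and $k-2$ variables with opposite values. They lie outside $\mathcal R(\xi)$, and their mean number is at least
$$Nr\,(1-O(1/k))\,\mathbb P\big(2\le{\rm Bin}(k,\delta)\le k-2\big).$$
They must all be absent for $\xi'$ to be good. For each $\delta$ there are at most $\kappa\binom Nj2^j\binom N{\delta N}$ choices of $\xi'$.

If $\delta\le k^{-1/2}$, the mean above is at least a positive absolute constant times $N$, while the number of choices is $e^{O(Nk^{-1/2}\ln k)}$. If $\delta>k^{-1/2}$, the mean exceeds $0.3N$ and the number of choices is below $e^{0.21N}$. These pairs thus contribute $o(\mathbb EZ)$ to $\mathbb EZ^2$.

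*Distant pairs, $\delta>1/20$.* Take a clause in $\mathcal R(\xi)\cap\mathcal R(\xi')$. There are $c,c'\in\mathcal C$ such that all its literals, except at most two, equal $c$ or $*$ in $\xi$ and $c'$ or $*$ in $\xi'$. The average over variables of the number of signs with this property is at most $19/20+2x_0<0.96$. So the number $n$ of such clauses present is Poisson with mean $\nu\le2k^2(0.96)^{k-2}N$.

Removing a clause preserves goodness. It raises $m(\xi)$ by at most one, since the variable it blocked can be added to $B$. Let $W_0$ and $W_0'$ be the two weights after the $n$ shared clauses are removed. Then $n$, $W_0$ and $W_0'$ are independent, $W(\xi)\le k^{3n}W_0$, and $\mathbb EW(\xi)\ge e^{-\nu}\mathbb EW_0$. The same holds for $\xi'$, so
$$\mathbb E[W(\xi)W(\xi')]\le e^{(k^6+1)\nu}\,\mathbb EW(\xi)\,\mathbb EW(\xi').$$

With $\epsilon_k=e^{-k/30}$, the three ranges give $\mathbb EZ^2\le e^{\epsilon_kN}(\mathbb EZ)^2+3e^{2N/k^3}\mathbb EZ$. By (11) and the Cauchy–Schwarz inequality,
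$$\mathbb P(\text{an unfrozen solution exists})\ge\tfrac12e^{-\epsilon_kN}\qquad\text{if }\ \Sigma(r)\ge k^{-9/4}. \tag{12}$$

### C. From exponentially small to high probability

Let each possible clause arrive in continuous time at rate $1/(\kappa\binom Nk)$, so that time $rN$ gives the standard ensemble. Let $H$ be the first time at which no unfrozen solution exists, capped at $N$. Appendix C proves that for fixed $0<\delta\le k^{-23}$ and large $N$,
$$\mathbb P(H\ge\mathbb EH+\delta N)\le e^{-(\delta/64)^4N}. \tag{13}$$

It follows that $\mathbb E|H-\mathbb EH|=2\,\mathbb E(H-\mathbb EH)_+=o(N)$. Hence $r_{\rm f}=\mathbb EH/N$ is a sharp threshold sequence, and $r_{\rm f}\le r_+$ by (8).

For large $k$ we have $\epsilon_k<(k^{-23}/64)^4$. So (12) and (13) force $r_{\rm f}\ge r-k^{-23}$ whenever $\Sigma(r)\ge k^{-9/4}$. This gives $r_{\rm f}\ge r_-$ and completes the proof of the Theorem.

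## V. Conclusions and perspectives

Unfrozen solutions of random $k$-SAT and NAE-$k$-SAT exist up to asymptotically half the satisfiability threshold. Just beyond that point, every solution has almost all its variables frozen. The transition occurs while the RS entropy (1) is still positive, close to $1/(2k^2\ln2)$.

We have not shown that $r_{\rm f}(k,N)$ converges as $N\to\infty$, and our arguments need $k$ to be very large. For regular formulas we prove only the upper bound. We do not treat hypergraph bicoloring, where all signs are positive, nor the finite horizon thresholds $l_T$ of [1]. The lower bound is non-constructive and gives no method for finding the solutions.

## Appendix A: Acyclic 2-SAT formulas

A literal is *pure* if its complement does not occur. Deleting the variables of a consistent set $J$ of pure literals, with their clauses, does not affect acyclicity, since these variables can be put last.

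Sum $(-1)^{|J|}$ over all such sets $J$. For the empty formula the sum is $(-1)^j$. For any other acyclic formula it vanishes, because the last non-isolated variable has exactly one pure literal. Taking expectations gives
$$\sum_i(-2)^i\binom ji e^{-\lambda[3\binom i2+2i(j-i)]}A_{j-i}=(-1)^je^{-4\lambda\binom j2}.$$
With $E_\lambda(y)=\sum_i(-y)^ie^{-\lambda\binom i2}/i!$, this reads
$$\sum_jA_j\frac{e^{\lambda j(j-1)}}{2^jj!}\,y^j=\frac{E_{2\lambda}(y/2)}{E_\lambda(y)}, \tag{A1}$$
a special case of the enumeration in [14].

The Mallows–Riordan identity [18] states that
$$-\ln E_\lambda(y)=\sum_{i\ge1}\frac{y^i}{i!}(1-e^{-\lambda})^{i-1}I_i(e^{-\lambda}),$$
where $I_i$ is a polynomial with nonnegative coefficients and $I_i(1)=i^{i-2}$. Recall that $\sum_i i^{i-2}e^{-i}/i!=1/2$. The series therefore converges absolutely for $|y|\le1/(e\lambda)$, and $E_\lambda$ has no zero in this disc. By dominated convergence, $-\lambda\ln E_\lambda(1/(e\lambda))\to1/2$ as $\lambda\to0$.

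At $y=1/(e\lambda)$ the right side of (A1) is thus $\exp[(\frac12-\frac14+o(1))/\lambda]$. Each term on the left is at most this value, and Stirling's formula gives (7).

For the lower bound, a formula that is not acyclic has a nonempty subformula in which no occurring literal is pure. Follow implications in it until a variable repeats. This produces $i\ge2$ distinct clauses on $i$ variables, in one of at most $2i(2j)^i$ patterns. Each pattern is present with probability at most $\lambda^i$. By Harris' inequality, $A_j\ge\exp(-\sum_i4i(2j\lambda)^i)$. This is bounded away from zero when $\lim2j\lambda<1$.

## Appendix B: The first moment of the weighted count

Fix $\xi$ with $j=x_0N$ white variables. Let $\mathcal E$ be the event that its whitening turns every variable white and that
$$Y_{(d)}\ge j+\min(d,N/k)-N/k^3\quad\text{for all }d. \tag{B1}$$
We show that
$$\mathbb P(\mathcal E)\ge(1-x_0)^{N-j}e^{N\int_{x_0}^1\ell-o(N)},\qquad \mathbb P\big(m(\xi)=O(k^{-7/3}N)\mid\mathcal E\big)\ge\tfrac13. \tag{B2}$$
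These events involve only blocking clauses. The residual formula is acyclic with probability bounded away from zero. The open clauses of length at least 3 have mean number at most $rN\sum_{i\ge3}(2kx_0)^i/i!+o(N)=O(N/k^3)$. By independence, (B2) gives $\mathbb EZ\ge\exp(N[F(x_0)-O(k^{-7/3}\ln k)])$. By (9) and (10) this is (11).

### 1. The probability of $\mathcal E$

For small $\gamma>0$, define a new law $\tilde{\mathbb P}$ of the i.i.d. release times. With probability $\gamma$, set $Y=j$. Otherwise draw $Y$ from the original law, restricted to $j<Y\le(1-\gamma)N$ and reweighted by $e^{-\ell(Y/N)}$.

Under $\tilde{\mathbb P}$, the quantity $N^{-1}\#\{v:Y_v\le yN\}$ converges in probability, uniformly on $[x_0,1-\gamma]$, to
$$G(y)=(1-x_0)\Big[\gamma+(1-\gamma)\frac{\Gamma(y)-x_0}{\Gamma(1-\gamma)-x_0}\Big].$$
By (5), $G(y)\ge y-x_0+\gamma^2$, so the whitening completes w.h.p. Also $G(y)\to y-x_0$ uniformly on $[x_0,x_2]$ as $\gamma\to0$. So (B1) holds w.h.p. when $\gamma$ is small.

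The log-likelihood ratio $\ln(d\mathbb P/d\tilde{\mathbb P})$ is a sum of bounded i.i.d. terms. Divided by $N$, it tends to $(1-x_0)\ln(1-x_0)+\int_{x_0}^1\ell\,d\Gamma$ as $N\to\infty$ and then $\gamma\to0$. The integral equals $\int_{x_0}^1\ell$, by (5) and the constancy of $\ell$ beyond $x_2$. This proves the first half of (B2).

### 2. The small closed sets

Condition on release times in $\mathcal E$. Among the possible clauses blocking $v$, those avoiding $U_{Y_v}$ are absent and those meeting $U_{Y_v-1}$ are unconditioned. If $Y_v>j$, at least one of the remaining ones is present, and they all contain $v_{Y_v}$. Choose a present one at random and call it the *link* of $v$. Its other $k-2$ variables are uniform outside $U_{Y_v}\cup\{v\}$.

For a small set $D$ and $v\in D$, let $n_v$ count the variables outside $D$ of lower rank than $v$. Put
$$I(D)=\sum_{v\in D}\min(n_v,N/2k).$$
By (B1), at least $\min(n_v,N/2k)-2N/k^3$ variables outside $D$ have rank at most $N/k$ and lie in $U_{Y_v-1}$. Take one of them, together with $k-2$ variables outside $D$ of rank above $N/k$. The clauses blocking $v$ on these variables are unconditioned, and they must be absent if $D$ is closed. For each choice of the first variable, their mean number is at least $(g_0/N)((1-2/k)^{k-2}-o(1))$, which exceeds $b=g_0/(8N)$. Thus
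$$\mathbb P(D\text{ closed})\le e^{-bI(D)+O(N/k^2)}.$$

The multiset $\{n_v\}$ determines $D$. Therefore
$$\sum_De^{-bI(D)/2}\le(N+1)\prod_{n=1}^N\big(1-e^{-b\min(n,N/2k)/2}\big)^{-1}=e^{O(N/k^2)}.$$
By a union bound, w.h.p. every small closed set has $I(D)\le C_1N^2/k^4$, with $C_1$ absolute.

Let $B_1$ consist of the first $k^{-7/3}N$ ranks, and put $\zeta=C_1k^{-5/3}$. A small closed set avoiding $B_1$ has all $n_v\ge k^{-7/3}N$, so its size is at most $\zeta N$. The union of two such sets is closed, and it is still small. Hence the union $D_*$ of all of them is either empty or again such a set.

Let $V$ consist of the first $2\zeta N$ ranks, and put $B_2=D_*\setminus V$. Each element of $B_2$ has $n_v\ge\zeta N$, so $|B_2|\le k^{-7/3}N$.

Let $B_3$ be the set of $v\in V$ that have no link, or whose link meets $V$ outside $\{v,v_{Y_v}\}$. By (B1), $\mathbb E|B_3|\le N/k^3+O(k\zeta^2N)=O(k^{-7/3}N)$.

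A small closed set avoiding $B_1\cup B_2\cup B_3$ would lie in $V$. The link of its element of lowest rank would then contain no other element of the set, a contradiction. So $m(\xi)\le|B_1|+|B_2|+|B_3|$, and Markov's inequality completes the proof of (B2).

## Appendix C: Concentration of the hitting time

Fix a variable $v$. Its *star* is the collection of clauses containing $v$ that arrive by time $N$. Let $S$ be a set of pairs $(\sigma,\pi)$ on the other variables. Write $S_t$ for the subset accepted by all clauses that avoid $v$ and arrive by time $t$. Let $h(S)$ be the probability that no element of $S$ extends to a pair accepted by the whole star. We first prove that
$$k^{20}\le T\le N\ \text{ and }\ \mathbb P(S_T\ne\emptyset)\ge\tfrac12\quad\Longrightarrow\quad h(S)\le T^{-3/2}. \tag{C1}$$

### 1. Short clauses

A *short clause* has $k-1$ literals on distinct variables other than $v$. It accepts $(\sigma,\pi)$ if, for each $c\in\mathcal C$, at least two of its literals differ from $c$. A collection of short clauses *kills* a set of pairs if no element is accepted by all of them.

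Suppose the short clause $(a_1,\dots,a_{k-1})$ kills a nonempty set. In each element, all its literals but at most one are then equal. Choose an element with an exceptional literal if there is one, and any element otherwise. Choose a triple $(a_1,a_2,a_i)$ that contains the exception, if any. Restrict to the elements that agree with the chosen one on this triple. On this nonempty subset, the other $k-4$ literals are constant, equal to the majority value of the triple. There are at most $8k$ choices for $i$ and the three values.

Now fix a set $R$, a triple of literals and their values. Let $R'\subset R$ be the corresponding subset. Let $f_t$ count the variables that are constant on $R'_t$, with $f_t=0$ if $R'_t=\emptyset$. Clauses violated throughout $R'_t$ arrive at rate at least $\rho_t=\binom{f_t}k/\binom Nk$, and the first one empties the set. Hence $\mathbb E\int_0^\infty\rho_t\,dt\le1$.

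Put $\chi=1-4/k$. The probability that $k-4$ further random literals are constant on $R'_t$, with a prescribed value, is at most
$$2^{4-k}\Big(\frac{f_t}{N-4}\Big)^{k-4}\le2^{4-k}\big(3\rho_t^{\chi}+o(1/N)\big).$$
For $f_t\ge k^2$ this follows from $\rho_t\ge((f_t-k)/N)^k$, and smaller $f_t$ are covered by the error term.

Take $t$ uniform in $[0,T]$ and apply Jensen's inequality. A uniform short clause kills $R_t$, with $R_t\ne\emptyset$, with probability at most $8k\cdot2^{4-k}\cdot4T^{-\chi}$.

Next draw a Poisson number of uniform short clauses, with mean $\mu=2^{k-11}T^\chi/k$. If they kill $S$ and $S_t\ne\emptyset$, one of them kills the nonempty part of $S_t$ accepted by its predecessors. The two events are independent, so
$$\tfrac12\,\mathbb P(\text{they kill }S)\le\mu\,k\,2^{9-k}T^{-\chi}=\tfrac14. \tag{C2}$$

### 2. Inserting one variable

Delete $v$ from the clauses of its star. This gives a random subset $Q$ of the set $\mathcal X$ of short clauses. Each element is included independently, with probability $p_0\le k2^k/|\mathcal X|$. Put $L=2^kT$. Outside an event of probability $O(k^2/T^2)$, the shortened clauses are distinct and $|Q|\le L$.

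If a shortened clause accepts a pair, the original clause accepts all its extensions. Moreover, any one clause of the star can be made to accept, by putting $v$ last and choosing its value. So if no element of $S$ extends, then $Q$ kills $S$, and it still does after any one element is removed.

We use the Park–Pham theorem [17] in the following form. Let $\mathcal F$ be a family of subsets of $\mathcal X$ of size at most $L$. Suppose a $p_1$-random subset contains a member of $\mathcal F$ with probability at most $1/2$. Then there is a family $\mathcal G$ such that every member of $\mathcal F$ contains a member of $\mathcal G$, and
$$\sum_{G\in\mathcal G}p_2^{|G|}\le\tfrac12,\qquad p_2=\frac{p_1}{K\ln L},$$
where $K$ is an absolute constant.

By (C2), this applies to the sets of size at most $L$ that kill $S$, with $p_1=\mu/(2|\mathcal X|)$. Note that $p_0<p_2$ for $T\ge k^{20}$. A set $Q$ as above contains either a member of $\mathcal G$ of size at least 2, or two singletons of $\mathcal G$. This has probability at most $(p_0/p_2)^2$. Hence
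$$h(S)=O\big(k^4(k+\ln T)^2T^{-2\chi}\big)=O(T^{-1.6}),$$
which proves (C1).

### 3. The exponential moment

Let $S$ be the set of all pairs on the variables other than $v$. Let $H_v\ge H$ be the time at which $S_t$ becomes empty, capped at $N$, and put $\Delta=H_v-H$. For $0<\theta\le k^{-69}$ and $k^{23}\le t\le1/\theta$, we claim that
$$\mathbb E[e^{\theta H_v};\Delta>t]\le2t^{-4/3}\,\mathbb Ee^{\theta H_v}. \tag{C3}$$

We may assume $t\le N$. Put $T=t^{8/9}$, and let $\tau$ be the first time at which $h(S_\tau)>T^{-3/2}=t^{-4/3}$. If $\Delta>t$, no element of $S_{H_v-t}$ extends. The star is independent of the process $(S_t)$, so the case $H_v-t<\tau$ contributes at most $t^{-4/3}\mathbb Ee^{\theta H_v}$.

For the other case, (C1) shows that $S_\tau$ survives each later interval of length $T$ with probability below $1/2$. Conditionally on the past at time $\tau$,
$$\mathbb E[e^{\theta(H_v-\tau)};H_v-\tau\ge t]\le\sum_{i\ge1}e^{i+1}2^{1-it/T}\le t^{-4/3}.$$
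Since $h(\emptyset)=1$, we have $\tau\le H_v$ whenever $\tau\le N$. Multiplying by $e^{\theta\tau}$ and averaging over $\{\tau\le N\}$ proves (C3).

Integrating (C3) gives
$$\mathbb E[e^{\theta H_v}\min(1,\theta^2\Delta^2)]\le(k^{46}\theta^2+6\theta^{4/3})\,\mathbb Ee^{\theta H_v}\le7\theta^{4/3}\,\mathbb Ee^{\theta H_v}.$$
Taking $t=1/\theta$ in (C3) also gives $\mathbb Ee^{\theta H_v}\le3\,\mathbb Ee^{\theta H}$.

We conclude by the entropy method [19]. Write ${\rm Ent}f=\mathbb Ef\ln f-\mathbb Ef\ln\mathbb Ef$, and let ${\rm Ent}_v$ and $\mathbb E_v$ act on the star of $v$ only. Then ${\rm Ent}f\le\sum_v\mathbb E\,{\rm Ent}_vf$. To see this, tensorize over the clauses grouped by their smallest variable, and note that enlarging a group increases its term.

Also ${\rm Ent}_vf\le\mathbb E_v[f\ln(f/a)-f+a]$ for any $a>0$ that does not depend on the star. With $f=e^{\theta H}$ and $a=e^{\theta H_v}$, the bracket equals $a[1-(1+\theta\Delta)e^{-\theta\Delta}]\le a\min(1,\theta^2\Delta^2)$. Therefore
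$$\frac{d}{d\theta}\Big(\frac{\ln\mathbb Ee^{\theta H}}{\theta}\Big)=\frac{{\rm Ent}\,e^{\theta H}}{\theta^2\,\mathbb Ee^{\theta H}}\le21N\theta^{-2/3}.$$
Integration yields $\ln\mathbb Ee^{\theta(H-\mathbb EH)}\le63N\theta^{4/3}$. Markov's inequality with $\theta=(\delta/64)^3$ gives (13).

## Appendix D: The regular ensemble

Let $r\ge r_+$, $d=l+1$ and $\eta=k^{-4}$. Draw a Poisson number of independent uniform variables, with mean $(1-\eta)dN$. Let $\mathcal D$ be the event that no variable is drawn more than $d$ times. The counts are independent Poisson variables and $d\ge2^k$, so
$$\mathbb P(\mathcal D)\ge(1-e^{-\eta^2d/2})^N\ge e^{-N/k^3}.$$

Condition on $\mathcal D$. Place the draws at random among the $dN$ positions of the clauses, fill the other positions at random with the missing occurrences, and add fair signs. By symmetry the arrangement is uniform. It has no repetition within a clause with probability bounded away from zero as $N\to\infty$, and conditioning on this gives the regular ensemble.

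Fewer than $(1-2\eta)dN$ draws occur with probability at most $e^{-\eta^2dN/2}=o(\mathbb P(\mathcal D))$. So, given $\mathcal D$, w.h.p. a fraction at least $1-2k^{-3}$ of the clauses consist entirely of draws. Keep the first $\lceil2^kr'N/\kappa\rceil$ of them, where $r'=r_+-k^{-3}$. Without the conditioning on $\mathcal D$, these are independent uniform clauses.

Having a solution with a long whitening passes to subformulas. By (8), this event has probability at most $e^{-2N/k^3}$ in the standard ensemble at density $r'$. By monotonicity, fixing the number of clauses costs at most a factor 2. Conditioning on $\mathcal D$ costs at most a factor $e^{N/k^3}$. The probability in the regular ensemble therefore tends to zero.

## Appendix E: The large $k$ expansions

Put $x_1=1-u$, so that $x_1g(x_1)=1$. Integrating by parts,
$$\int_0^1\ell(\max(y,x_1))\,dy=-\ln(1-u)-rku^{k-1}+r(k-1)\big[u^k-(1-x_2)^k\big]-(k-2)(x_2-x_1).$$
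Using $r(k-1)u^k=r(k-1)u^{k-1}-u/k$ and $rk(1-x_2)^{k-1}=w$, this equals $s-\ln2+r$. Since $\ell'=g_0(1+O(1/k))$ on $[0,x_1]$,
$$s-\Psi=\int_0^{x_1}(\ell(x_1)-\ell(y))\,dy=\frac1{2g_0}+O(k^{-3}),$$
which gives (9).

The same integration from $0$ yields
$$\Psi=\ln2-2r+\ln g_0-(k-2)x_2-\tfrac{k-1}{k}w(1-x_2).$$
With $\Lambda_r=\ln(rk/w)$, we have $x_2=1-e^{-\Lambda_r/(k-1)}$ and $\ln g_0=\Lambda_r+w+\ln(1-e^{-w})$. Expanding,
$$s(r)=\ln2-2r+\frac1k\Big[\frac{\Lambda_r^2}2+(w+1)\Lambda_r+w-\frac1w\Big]+O\Big(\frac{\ln^3k}{k^2}\Big),$$
and (2) follows.

Finally, differentiate (1), using $du/dr=(1+O(1/k))(1-u)/r$. The dependence through $u$ contributes $1/r+O(1/k)$, and the last term contributes $-1/r+O(\ln k/k)$. What remains is $-(1+u^{k-1})$. Hence $s'=-2+O(\ln k/k)$.

## References

[1] A. Braunstein, L. Dall'Asta, G. Semerjian and L. Zdeborová, *The large deviations of the whitening process in random constraint satisfaction problems*, arXiv:1602.01700.

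[2] J. Ding, A. Sly and N. Sun, *Proof of the satisfiability conjecture for large k*, Ann. Math. **196**, 1 (2022).

[3] G. Carenini, ECCC reports TR26-145 and TR26-229 (2026).

[4] OpenAI, *A limiting satisfiability threshold for every fixed clause size*; *Computing the random 3-SAT threshold*; *Variance of the random k-SAT hitting time*, preprints (2026). See also D. Gamarnik, arXiv:2611.10139.

[5] P. Zakharov, *Threshold existence for random NAE-k-SAT and random hypergraph 2-colourability*, arXiv:2611.01338.

[6] D. Panchenko, *The satisfiability threshold for random K-SAT and the zero-temperature Mézard–Parisi formula*, arXiv:2611.35973.

[7] D. Achlioptas and F. Vorobyev, *The random k-SAT threshold*, arXiv:2612.21251.

[8] E. Maneva, E. Mossel and M. Wainwright, *A new look at survey propagation and its generalizations*, J. ACM **54** (2007).

[9] D. Achlioptas and F. Ricci-Tersenghi, *On the solution-space geometry of random constraint satisfaction problems*, arXiv:cs/0611052.

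[10] L. Zdeborová and F. Krzakala, *Phase transitions in the coloring of random graphs*, Phys. Rev. E **76**, 031131 (2007).

[11] M. Molloy and R. Restrepo, *Frozen variables in random boolean constraint satisfaction problems*, arXiv:1209.4829.

[12] S. Janson, T. Łuczak, T. Turova and T. Vallier, *Bootstrap percolation on the random graph $G_{n,p}$*, arXiv:1012.3535.

[13] O. Angel and B. Kolesnik, *Large deviations for subcritical bootstrap percolation on the random graph*, arXiv:1705.06815.

[14] S. Dovgal, É. de Panafieu and V. Ravelomanana, *Exact enumeration of satisfiable 2-SAT formulae*, arXiv:2108.08067.

[15] A. Coja-Oghlan and K. Panagiotou, *The asymptotic k-SAT threshold*, Adv. Math. **288**, 985 (2016).

[16] A. Frieze, *On the independence number of random graphs*, Discrete Math. **81**, 171 (1990).

[17] J. Park and H. T. Pham, *A proof of the Kahn–Kalai conjecture*, J. Amer. Math. Soc. **37**, 235 (2024).

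[18] C. Mallows and J. Riordan, *The inversion enumerator for labeled trees*, Bull. Amer. Math. Soc. **74**, 92 (1968).

[19] S. Boucheron, G. Lugosi and P. Massart, *Concentration Inequalities* (Oxford University Press, 2013).
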